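# Beilinson's conjecture for Kuga–Sato varieties over Shimura curves

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $V$ be a smooth projective variety over $\mathbb Q$ and $n>i/2+1$. Beilinson [Be1] conjectured that the regulator

$$r_{\mathcal D}:H^{i+1}_{\mathcal M}(V,n)_{\mathbb Z}\otimes\mathbb R\to H^{i+1}_{\mathcal D}(V_{/\mathbb R},\mathbb R(n))$$

is an isomorphism whose determinant is the leading coefficient $L^*(H^i(V),i+1-n)$. The *weak* conjecture asks for a subspace of motivic cohomology with these properties. Beilinson treated modular curves in [Be2]. The extension to Kuga–Sato varieties over modular curves, i.e., to forms of higher weight, is due to Deninger and Scholl [DS]. In both cases the elements are products of Eisenstein symbols, which are attached to the cusps.

A Shimura curve has no cusps. Ramakrishnan [R] nevertheless obtained the weak conjecture for Shimura curves over $\mathbb Q$, by transporting Beilinson's elements with Faltings' isogeny theorem. In higher weight such a transport would require algebraic cycles inducing the Jacquet–Langlands correspondence. Their existence is an open case of the Tate conjecture. We construct the elements directly and prove:

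**Theorem.** *Let $X$ be the Shimura curve of level $N\ge3$ attached to an indefinite quaternion division algebra over $\mathbb Q$. Let $V=A^r$, $r\geq 0$, be a fibre power of the universal abelian surface $A\to X$. Let $n>i/2+1$.*

**a)** *The regulator $r_{\mathcal D}$ above is surjective.*

**b)** *If moreover $n>i$, there is a $\mathbb Q$-subspace $\mathcal P\subset H^{i+1}_{\mathcal M}(V,n)_{\mathbb Z}$ such that $r_{\mathcal D}$ maps $\mathcal P\otimes\mathbb R$ isomorphically onto $H^{i+1}_{\mathcal D}(V_{/\mathbb R},\mathbb R(n))=H^i(V(\mathbb C),\mathbb R(n-1))^+$, and*

$$\det r_{\mathcal D}(\mathcal P)=L^*(H^i(V),i+1-n)\cdot\det H^i(V(\mathbb C),\mathbb Q(n-1))^+ .$$

The more precise corollary 1.4.2 covers each eigenform, of any weight $\geq 2$, at each non-critical integer. For $i/2+1<n\le i$ some constituents of $H^i(V)(n)$ may be critical. They do not contribute to Deligne cohomology, and we do not discuss Deligne's period conjecture for them. Nothing is claimed about injectivity of $r_{\mathcal D}$ on the whole of motivic cohomology.

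Here is the idea. The polylogarithm of the abelian surface $A$, restricted to a torsion section, is a class of degree $3$ on $X$. We need degree $2$. However, a group $\Gamma$ of quaternion units acts on $A$ *over* $X$, and the polylogarithm is equivariant. Cap product with a $1$-cycle of $\Gamma$ lowers the degree by one. Now $\Gamma$ is also the fundamental group of each component of $X(\mathbb C)$. Hence the regulator of this construction is an operator on the first cohomology of $X(\mathbb C)$. The polylogarithm is rigid, being determined by its residue and its invariance under traces. This allows us to replace it by an explicit Fourier series. After unfolding, the operator turns out to be the derivative at $s=0$ of a Godement–Jacquet zeta integral.

The rigidity of polylogarithms goes back to Beilinson and Levin [BeL]. Their motivic construction on abelian schemes by means of traces is due to Kings [K], see also [HuK]. Equivariant versions appear in [NS], [BKL] and [KS]. The closest construction is that of Sharifi and Venkatesh [SV]. They use the action of $\mathrm{GL}_2(\mathbb Z)$ on the square of an elliptic curve to map the homology of a modular curve to its $K_2$, and they point out the analogy with theta kernels (cf. also [BCG]). Our Fourier series is modelled on the currents of Nori [No] and Levin [L].

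**Overview:** The elements are constructed in chapter 1, and the main results are stated in section 1.4. Chapter 2 proves them, using three statements which are established in the appendices. Appendix A constructs the equivariant polylogarithm, appendix B computes its regulator, and appendix C evaluates an archimedean integral.

## 0 Notations and conventions

Base schemes $S$ are regular and of finite type over $\mathbb Z$, $\mathbb Q$ or $\mathbb C$. Let $\mathrm{DM}(S)$ be the category of étale motives with rational coefficients [CD]. A complex $T$ of étale sheaves of $\mathbb Q$-vector spaces on smooth $S$-schemes defines a motive, and we put $H^i_{\mathcal M}(T,n)=\mathrm{Hom}(T,\mathbb Q(n)[i])$. A smooth scheme $Y$ stands for the sheaf $\mathbb Q[Y]$. Then $H^i_{\mathcal M}(Y,n)=K_{2n-i}(Y)^{(n)}_{\mathbb Q}$. In particular $H^i_{\mathcal M}(Y,0)=0$ for $i\ne0$. The transfer $f_*$ along a finite étale map comes from a morphism of sheaves.

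An abelian scheme $A/S$ of relative dimension $g$ has a natural decomposition $\bigoplus_qM_q(A)$ in $\mathrm{DM}(S)$, see [AHP]. Multiplication $[a]$ acts on $M_q(A)$ by $a^q$, the functor $M_1$ is additive, and $M_{2g}(A)=\mathbb Q(g)[2g]$.

Real Deligne–Beilinson cohomology extends to motives over $\mathbb C$. The regulator and the map $H^{i-1}(-,\mathbb C/\mathbb R(n))\to H^i_{\mathcal D}(-,\mathbb R(n))$ are natural transformations ([Hu], [HS]). On complexes of smooth varieties it is computed by the total complex of logarithmic forms, on which transfers act as traces. We identify $\mathbb C/\mathbb R(n)=\mathbb R(n-1)$.

For $V$ smooth and projective over $\mathbb Q$, the integral part $H^*_{\mathcal M}(V,n)_{\mathbb Z}$ is the one defined by Scholl [S]. It is stable under algebraic correspondences. If $V$ has a regular proper flat model, it is the image of the motivic cohomology of that model.

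**Definition 0.0.1.** *Let $\Gamma$ be a group with fixed generators $\gamma_1,\dots,\gamma_d$, acting on $Y$. We put*

$$Y_\Gamma=\mathrm{Cone}\big((\gamma_\nu-1)_\nu:\mathbb Q[Y]^d\to\mathbb Q[Y]\big).$$

This is the homotopy quotient by the *free* group on the $\gamma_\nu$. In every cohomology theory, also with supports, there are exact sequences

$$H^{i-1}(Y)^d\to H^i(Y_\Gamma)\to H^i(Y)^\Gamma\to0. \tag{1}$$

The symbol $\doteq$ denotes equality up to a factor in $\mathbb Q^\times$ which depends only on the data $B,N,m,k$ introduced below.

## 1 Eisenstein classes and the cap product construction

### 1.1 The Shimura curve

Let $B$ be an indefinite quaternion division algebra over $\mathbb Q$, with reduced trace $\mathrm{Tr}$ and reduced norm $\mathrm{Nm}$. Fix a maximal order $\mathcal O$ and an isomorphism $B_{\mathbb R}=M_2(\mathbb R)$. Put $G=B^\times$ and $\mathcal H=\mathbb C\smallsetminus\mathbb R$.

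For $N\ge3$ let $X=X(N)$ be the moduli scheme over $\mathbb Q$ of abelian surfaces $A$ with a right $\mathcal O$-action and a generator $t_1$ of the $\mathcal O$-module $A[N]$. It is a smooth projective curve. Let $K\subset\widehat{\mathcal O}^\times$ and $\Gamma\subset\mathcal O^\times$ be the subgroups of elements $\equiv1\bmod N$. Then

$$X(\mathbb C)=G(\mathbb Q)\backslash\mathcal H\times G(\mathbb A_f)/K=\mathcal O^\times\backslash\mathcal H\times(\mathcal O/N)^\times .$$

The fibre of $A$ over $(\tau,u)$ is $B_{\mathbb R}/\mathcal O$, with $t_1=u/N$. Its Hodge filtration $F^0_\tau\subset B_{\mathbb C}$ consists of the matrices whose columns are multiples of $e_\tau=(\tau,1)^t$. Complex conjugation $F_\infty$ acts on $A(\mathbb C)$ by $(\tau,u,v)\mapsto(\bar\tau,u,v)$.

We let $\Gamma$ act on $A$ over $X$ by $v\mapsto v\gamma^{-1}$. This action fixes the sections $t_b=t_1b$ for $b\in\mathcal O/N$.

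Representations of $G$ define local systems on $X(\mathbb C)$, denoted by the same letter. The left module $B$ gives the fibrewise homology $H=H_1(A,\mathbb Q)$. Fix $m\geq 0$ and put

$$W=B^{\otimes m},\qquad \rho(g)=\text{left multiplication by }g^{\otimes m}.$$

Over $\mathbb Q$ we have $W=\bigoplus_{k+2j=m}W_{k,j}$ with $k,j\geq0$, where $W_{k,j}\otimes\mathbb C$ is a multiple of $\mathrm{Sym}^k\otimes\det^j$.

Except in the two corollaries of 1.4 and their proofs, we assume $12\mid N$. We call $b\in\mathcal O/N$, or the section $t_b$, *admissible* if its additive order is divisible by two different primes.

**Lemma 1.1.1.** *$X$ has a regular projective flat model $\mathfrak X$ over $\mathbb Z$ to which $A$, the $\mathcal O$-action and the $t_b$ extend. Admissible sections do not meet the zero section.*

*Proof.* Drinfeld's moduli stack of $\mathcal O$-abelian surfaces is proper over $\mathbb Z$ ([KRY], chapter 3). Consider its normalization in $X$. Over $\mathbb Z[1/3]$ and $\mathbb Z[1/2]$ it is finite over the fine moduli schemes of level $3$ and $4$ respectively. It is therefore a projective arithmetic surface. Let $\mathfrak X$ be a resolution. The $t_b$ extend because $A[N]$ is finite and $\mathfrak X$ is normal. Near any given point, an admissible section has a multiple whose exact order is a prime invertible at that point. This multiple does not vanish there. □

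### 1.2 The Eisenstein classes

Let $\mathcal G\to A\times_{\mathfrak X}A^\vee$ be the Poincaré $\mathbb G_m$-torsor, and let $P$ be its $m$-th fibre power over $A$. Put $Z=(A^\vee)^m$. Since $\mathcal G$ is a biextension, $P$ carries two compatible group laws:

- over $A$, it is the semi-abelian scheme $\mathcal G^m$;
- over $Z$, it is an extension of $A$ by $\mathbb G_m^m$.

We write $[a]:P\to P$ for multiplication in the *second* law. It has degree $a^{m+4}$. The group $\Gamma$ acts on $A^\vee$, $Z$ and $P$ by functoriality.

The fibre of $P$ over the zero section of $A$ is $P_0=Z\times\mathbb G_m^m$, with coordinates $u_1,\dots,u_m$ on $\mathbb G_m^m$. Let

$$\delta=\{u_1,\dots,u_m\}\in H^m_{\mathcal M}(P_0,m)=H^{m+4}_{\mathcal M,P_0}(P,m+2).$$

Put $c=N+1$, $D=A[c]$, $U=A\smallsetminus D$, and

$$E=c^4-c^{-m}[c]^*.$$

For $a\in\{2,3\}$ we have $[a]^{-1}U\subset U$. Hence, where $a$ is invertible, the transfer $[a]_*$ acts on the cohomology of $P_U$. For the same reason it acts on cohomology with supports in $P_0$ or $P_D$.

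**Proposition 1.2.1.** *Let $a\in\{2,3\}$, and let the base be $\mathfrak X[1/a]$ or $X$.*

**a)** *$\delta$ has a unique $[a]_*$-invariant lift $\delta_\Gamma\in H^{m+4}_{\mathcal M,P_0}(P_\Gamma,m+2)$.*

**b)** *There is a unique $[a]_*$-invariant class*

$$\mathcal P\mathrm{ol}\in H^{m+3}_{\mathcal M}((P_U)_\Gamma,m+2)$$

*with residue $E\delta_\Gamma$.*

**c)** *Over $X$ these classes do not depend on $a$.*

The proof is given in appendix A.

Let $t$ be an admissible section. It lies in $U$, because $ct=t$. The extension $\mathcal G_t$ of $A^\vee$ by $\mathbb G_m$ is killed by $N$, so there is a unique homomorphism $A^\vee\to\mathcal G_t$ lifting multiplication by $N$. Its $m$-th power is a $\Gamma$-equivariant map $\sigma_t:Z\to P_U$.

**Definition 1.2.2.** *The* Eisenstein class *of $t$ is*

$$\mathrm{Eis}(t)=\sigma_t^*\mathcal P\mathrm{ol}\in H^{m+3}_{\mathcal M}(Z_\Gamma,m+2).$$

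### 1.3 The cap product construction

Let $M=M_1(A^\vee)^{\otimes m}$. It is the summand of $Z$ on which multiplication by $2$ in each factor acts by $2$. Let $M_\Gamma$ be the corresponding generalized eigensummand of $Z_\Gamma$. We have a triangle in $\mathrm{DM}(\mathfrak X)$

$$M^d\xrightarrow{(\gamma_\nu-1)}M\to M_\Gamma\to M^d[1].$$

By additivity of $M_1$, the algebra $B^{\otimes m}$ acts on $M$. Since $H^1(A^\vee)(1)=H_1(A)$, the Betti cohomology of $M$ is $H^{*-m}(X(\mathbb C),W)(-m)$. Here $B^{\otimes m}$ acts by right multiplication on $W$, and $\gamma^*$ acts as $\gamma^{\otimes m}$.

The step $F^{m+2}$ of the de Rham complex of $M$ is zero. Hence, over $\mathbb C$, Deligne cohomology of $M$ and $M_\Gamma$ in weight $m+2$ is Betti cohomology with coefficients in $\mathbb C/\mathbb R(m+2)$, shifted by one. In particular

$$H^{m+2}_{\mathcal D}(M_{\mathbb C},\mathbb R(m+2))=H^1(X(\mathbb C),W\otimes\mathbb R(1)).$$

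Every class in $H_1(\Gamma,W)$ is represented by a *cycle*, i.e., by a tuple $\xi=(\xi_\nu)\in W^d$ with $\sum(\gamma_\nu^{\otimes m}-1)\xi_\nu=0$. A cycle defines a morphism $M\to M^d$ whose composition with $(\gamma_\nu-1)$ vanishes. Choose a lift $\tilde\xi:M[1]\to M_\Gamma$ in $\mathrm{DM}(\mathfrak X)$.

**Definition 1.3.1.** *Over $X$ we put*

$$z(t,\xi)=\tilde\xi^*\mathrm{Eis}(t)\in H^{m+2}_{\mathcal M}(M,m+2)\subset H^{m+2}_{\mathcal M}(Z,m+2).$$

**Lemma 1.3.2.** *The class $z(t,\xi)$ is integral.*

*Proof.* The abelian scheme $Z/\mathfrak X$ is a regular proper flat model. By 1.2.1 the class extends over $\mathfrak X[1/2]$ and over $\mathfrak X[1/3]$. So its boundary in the localization sequence vanishes at every prime. □

Let $H^1(X(\mathbb C),W)^-$ be the $(-1)$-eigenspace of $F_\infty$, so that

$$2\pi i\,H^1(X(\mathbb C),W)^-=H^1(X(\mathbb C),W(1))^+ .$$

Let $\eta\in H^1(X(\mathbb C),W)^-$ and $u'\in(\mathcal O/N)^\times$. Choose a cycle $\xi_{u'}$ which is Poincaré dual to the restriction of $\eta$ to the component $\Gamma\backslash\mathcal H^+\times\{u'\}$.

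**Definition 1.3.3.** *For $\varphi:\mathcal O/N\to\mathbb Q$ supported on admissible elements, put*

$$z(\varphi,\eta)=\sum_{b\in\mathcal O/N}\ \sum_{u'\in(\mathcal O/N)^\times}\varphi(b)\,z(t_{bu'^{-1}},\xi_{u'})\in H^{m+2}_{\mathcal M}(M,m+2)_{\mathbb Z}.$$

**Remark:** The choices made here do not affect the regulator, as theorem 1.4.1 shows. For $m=0$ the construction attaches elements of $K_2(X)_{\mathbb Q}$ to closed geodesics on $X(\mathbb C)$.

### 1.4 The main theorem

We view $W$-valued forms on the tower of Shimura curves as forms on $\mathcal H\times G(\mathbb A_f)$ with $\eta(\ell\tau,\ell g)=\rho(\ell)\eta(\tau,g)$ for $\ell\in G(\mathbb Q)$. The group $G(\mathbb A_f)$ acts by $(R(y)\eta)(\tau,g)=\eta(\tau,gy)$. This action commutes with $F_\infty$ and is rational on cohomology.

The cohomology $H^1(X(\mathbb C),W_{k,j})\otimes\mathbb C$ is a sum of copies of spaces $\pi_f^K$. Here $\pi$ is an automorphic representation of $G$, and $\pi_\infty$ is the discrete series of weight $k+2$ twisted by $|\det|^{-m/2}$. By [JL] there is a newform $f_\pi$ of weight $k+2$ with

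$$L(\pi_f,s-\tfrac12)=L(f_\pi,s-j).$$

This function has a simple zero at $s=0$.

Give $\widehat{\mathcal O}^\times$ volume $1$. For a Schwartz function $\Phi$ on $B\otimes\mathbb A_f$ consider the operators on cohomology

$$\mathcal Z(\Phi,s)=\int_{G(\mathbb A_f)}\Phi(y)|\mathrm{Nm}\,y|^sR(y)\,dy,\qquad \mathcal Z^\vee(\Phi,s)=\int_{G(\mathbb A_f)}\Phi(y)|\mathrm{Nm}\,y|^sR(y^{-1})\,dy .$$

They are defined by analytic continuation [GJ]. We regard functions on $\mathcal O/N$ as Schwartz functions supported on $\widehat{\mathcal O}$.

**Theorem 1.4.1 (The main theorem).** *Let $\varphi$ be as in 1.3.3 and $\eta\in H^1(X(\mathbb C),W_{k,j})^-$. Then $\mathcal Z(\varphi,0)=0$ and*

$$r_{\mathcal D}\,z(\varphi,\eta)\doteq 2\pi i\cdot\mathcal Z'(\varphi,0)\,\eta .$$

Let $\Lambda$ be the operator on $H^1(X(\mathbb C),W)\otimes\mathbb C$ which is multiplication by $L'(f_\pi,-j)$ on the $\pi$-isotypic part.

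**Corollary 1.4.2.** *For all $N\ge3$ and $m\ge0$,*

$$r_{\mathcal D}\big(H^{m+2}_{\mathcal M}(M,m+2)_{\mathbb Z}\big)\supset\Lambda\cdot H^1(X(\mathbb C),W(1))^+ .$$

**Corollary 1.4.3.** *The theorem of the introduction holds.*

The proof of 1.4.1 is completed in 2.3. The corollaries are deduced in 2.4.

## 2 Proof of the main theorem

### 2.1 Translation to an integral kernel

Let $\mathfrak h$ be the quotient of $\mathcal H$ by complex conjugation, with its hyperbolic metric. For $w=gi\in\mathfrak h$ with $g\in\mathrm{SL}_2(\mathbb R)$, put $Q_w=(gg^t)^{-1}$.

Fix $w_0\in\mathfrak h$. If $\Gamma$ acts on $Y$, a $\Gamma$-invariant form on $Y\times\mathfrak h$ defines a cochain on $Y_\Gamma$: restrict it to $w_0$, and integrate it along the geodesics from $w_0$ to the $\gamma_\nu^{-1}w_0$. With the usual signs this is a morphism of complexes.

For $0\ne\ell\in B_{\mathbb R}$ and $(\tau,w,\theta)\in\mathcal H\times\mathfrak h\times[0,1]$ put

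$$h=(1-\theta)\,e_\tau\bar e_\tau^{\,t}+\theta\,\bar e_\tau e_\tau^{\,t},\qquad x_\ell=\frac{h\,\ell^tQ_w}{\mathrm{Tr}(\ell h\ell^tQ_w)}\in B_{\mathbb C}.$$

The denominator is $(\overline{\ell e_\tau})^tQ_w(\ell e_\tau)>0$. We write it as $2|\mathrm{Im}\,\tau|\cdot\|\ell\|^2$. For invertible $\ell$ one has

$$\|\ell\|^2=|\mathrm{Nm}\,\ell|\cosh \mathrm{dist}(\ell\tau,w).$$

The following properties are immediate.

1. $x_\ell$ is smooth and homogeneous of degree $-1$ in $\ell$, and $\mathrm{Tr}(\ell x_\ell)=1$.
2. $x_\ell\in F^0_\tau$ for $\theta=0$, and complex conjugation replaces $\theta$ by $1-\theta$.
3. $x_{g'\ell g^{-1}}(g\tau,g'w,\theta)=g\,x_\ell(\tau,w,\theta)\,g'^{-1}$ for $g,g'\in\mathrm{GL}_2(\mathbb R)$.

Let $\mathrm{vol}$ be the constant $4$-form of mass $1$ on $B_{\mathbb R}/\mathcal O$. (The complex orientation is the same for all $\tau$.) We define $2$-forms on $\mathcal H\times\mathfrak h$ with values in $W_{\mathbb C}$ by

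$$\kappa_\ell=\int_{\theta\in[0,1]}x_\ell^{\otimes m}\ \mathrm{vol}(x_\ell,dx_\ell,dx_\ell,dx_\ell).$$

They are homogeneous of degree $-m-4$ in $\ell$. By property 3, for invertible $\ell$,

$$\kappa_\ell(\tau,w)=(\mathrm{Nm}\,\ell)^{-2}\rho(\ell)^{-1}\kappa_1(\ell\tau,w). \tag{2}$$

Let $\psi(z)=e^{2\pi iz}$, and let $\mathcal O^\sharp$ be the dual of $\mathcal O$ under $\mathrm{Tr}$. For a non-zero torsion section $t$ put

$$\Theta_t=\lim_{\epsilon\to0^+}\sum_{0\ne\ell\in\mathcal O^\sharp}\psi(\mathrm{Tr}\,\ell t)\,\|\ell\|^{-2\epsilon}\kappa_\ell .$$

The series converges absolutely if $m+2\epsilon>0$. The limit exists locally uniformly. Indeed, multiply the series by $1-\psi(\mathrm{Tr}\,\ell_0t)\neq0$ for a suitable $\ell_0\in\mathcal O^\sharp$. This replaces the coefficients by their differences, which are $O(\|\ell\|^{-5})$ uniformly for $0\le\epsilon\le1$.

**Theorem 2.1.1.** *For admissible $t$, the form $\Theta_t$ on $X(\mathbb C)\times\mathfrak h$ is closed and $\Gamma$-invariant. In $H^{m+3}_{\mathcal D}(M_{\Gamma,\mathbb C},\mathbb R(m+2))$ we have*

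$$r_{\mathcal D}\,\mathrm{Eis}(t)\doteq(2\pi i)^{-m-2}[\Theta_t].$$

This is proved in appendix B.

**Corollary 2.1.2.** *Let $\xi_{u'}$ be Poincaré dual to the closed form $\eta(\cdot,u')$. Then, with coefficients multiplied in the algebra $B^{\otimes m}$,*

$$r_{\mathcal D}\,z(t,\xi_{u'})\doteq(2\pi i)^{-m-2}\Big[\int_{w\in\Gamma\backslash\mathcal H^+}\Theta_t\wedge\eta(w,u')\Big].$$

*Proof.* Up to shift and twist, the cohomological Betti realization of $M_\Gamma$ over $X(\mathbb C)$ is the complex of local systems $[W\to W^d]$. The realization of $\tilde\xi$ maps this complex to $W[-1]$, and is given on $W^d[-1]$ by $(h_\nu)\mapsto\sum h_\nu\xi_\nu$. There is only one such morphism, as $\mathrm{Ext}^{-1}(W,W)=0$. So $\tilde\xi^*$ is integration over the $1$-cycle $\sum[w_0,\gamma_\nu^{-1}w_0]\otimes\xi_\nu$ on $\Gamma\backslash\mathfrak h$. Now apply 2.1.1 and Poincaré duality. □

### 2.2 Unfolding

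Let $\mathcal H_\tau$ be the half plane containing $\tau$, with its complex orientation. For a $W$-valued $1$-form $\eta$ on $X(\mathbb C)$ and $\epsilon\ge0$, put

$$(\mathcal K_\epsilon\eta)(\tau,g)=\int_{w\in\mathcal H_\tau}\big(\cosh\mathrm{dist}(\tau,w)\big)^{-\epsilon}\,\kappa_1(\tau,w)\wedge\eta(w,g).$$

**Proposition 2.2.1.** *$\mathcal K_\epsilon\eta$ is a $W$-valued $1$-form on $X(\mathbb C)$, and it converges uniformly to $\mathcal K_0\eta$ as $\epsilon\to0$. If $\eta$ is closed with values in $W_{k,j}$, then $\mathcal K_0\eta$ is closed and $[\mathcal K_0\eta]\doteq2\pi i\,[\eta]$.*

This is proved in appendix C.

View $\psi$ also as a character of $\mathbb A_f/\widehat{\mathbb Z}=\mathbb Q/\mathbb Z$. Put $\Phi(y)=\varphi(Ny)$. The self-dual volume of $\widehat{\mathcal O}$ for $\psi(\mathrm{Tr}\,yy')$ is the rational number $1/\mathrm{disc}\,B$. So the Fourier transform $\widehat\Phi$ is supported on $\widehat{\mathcal O}^\sharp$, and there

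$$\widehat\Phi(y)\doteq\sum_{b\in\mathcal O/N}\varphi(b)\,\psi(\mathrm{Tr}(yb)/N).$$

**Proposition 2.2.2.** *In the situation of 1.4.1,*

$$r_{\mathcal D}\,z(\varphi,\eta)\doteq(2\pi i)^{-m-1}\mathcal Z^\vee(\widehat\Phi,2)\,\eta .$$

*Proof.* Represent $\eta$ by a closed form with $F_\infty^*\eta=-\eta$. At $(\tau,u)$ the section $t_{bu'^{-1}}$ equals $ubu'^{-1}/N$. By 2.1.2, the class $(2\pi i)^{m+2}r_{\mathcal D}z(\varphi,\eta)$ is therefore represented, up to a rational factor, by the limit for $\epsilon\to0$ of

$$I_\epsilon(\tau,u)=\sum_{u'}\int_{w\in\Gamma\backslash\mathcal H^+}\ \sum_{0\ne\ell\in\mathcal O^\sharp}\widehat\Phi(u'^{-1}\ell u)\,\|\ell\|^{-2\epsilon}\kappa_\ell(\tau,w)\wedge\eta(w,u').$$

Here $u$ and $u'$ are lifted to $\widehat{\mathcal O}^\times$. Every $\ell$ in this sum is invertible, because $B$ is a division algebra. We unfold the action of $\Gamma$ on $\ell$ from the left and use (2). Both $\eta$ and the orientation change sign under conjugation, so the integral over $\mathcal H^+$ equals the integral over $\mathcal H_{\ell\tau}$. We obtain

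$$I_\epsilon(\tau,u)=\sum_{u'}\ \sum_{\ell\in\Gamma\backslash G(\mathbb Q)}\widehat\Phi(u'^{-1}\ell u)\,|\mathrm{Nm}\,\ell|^{-2-\epsilon}\rho(\ell)^{-1}(\mathcal K_\epsilon\eta)(\ell\tau,u').$$

Put $y=u'^{-1}\ell u$. Since $G(\mathbb A_f)=\widehat{\mathcal O}^\times G(\mathbb Q)$, each coset in $K\backslash G(\mathbb A_f)$ occurs exactly $[\mathcal O^\times:\Gamma]$ times. The adelic absolute value $|\mathrm{Nm}\,y|$ equals $|\mathrm{Nm}\,\ell|^{-1}$, and

$$\rho(\ell)^{-1}(\mathcal K_\epsilon\eta)(\ell\tau,u')=(\mathcal K_\epsilon\eta)(\tau,uy^{-1}).$$

Thus

$$I_\epsilon\doteq\int_{G(\mathbb A_f)}\widehat\Phi(y)|\mathrm{Nm}\,y|^{2+\epsilon}R(y^{-1})\mathcal K_\epsilon\eta\ dy,$$

with absolute and uniform convergence for $\epsilon>0$.

Apply the harmonic projection $\mathrm{pr}$ onto the finite dimensional space $H^1(X(\mathbb C),W_{\mathbb C})$. It is continuous, commutes with Hecke operators, and sends closed forms to their classes. We get $\mathrm{pr}\,I_\epsilon\doteq\mathcal Z^\vee(\widehat\Phi,2+\epsilon)\,\mathrm{pr}\,\mathcal K_\epsilon\eta$. By Deligne's bound for the forms $f_\pi$, the operator $\mathcal Z^\vee(\widehat\Phi,s)$ on cohomology is holomorphic for $\mathrm{Re}\,s>(3-m)/2$. Let $\epsilon\to0$ and use 2.2.1. □

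### 2.3 End of proof

*Proof.* (of theorem 1.4.1) Put $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$. Divide the global functional equation of the zeta integrals of $B$ by the local one at infinity ([GJ]; [JL], §§13–14). On the cohomology of $W_{k,j}$ this gives

$$\mathcal Z(\Phi,s)=\pm i^k\,\frac{\Gamma_{\mathbb C}(k+j+2-s)}{\Gamma_{\mathbb C}(s-j)}\ \mathcal Z^\vee(\widehat\Phi,2-s).$$

The denominator has a simple pole at $s=0$, with residue in $(2\pi)^j\mathbb Q^\times$. The value of the numerator lies in $(2\pi)^{-k-j-2}\mathbb Q^\times$. Since $m=k+2j$, we get $\mathcal Z(\Phi,0)=0$ and

$$\mathcal Z'(\Phi,0)\doteq(2\pi i)^{-m-2}\mathcal Z^\vee(\widehat\Phi,2).$$

Finally $\mathcal Z(\Phi,s)=N^{2s-m}\mathcal Z(\varphi,s)$. The theorem now follows from 2.2.2. □

### 2.4 Proof of the corollaries

*Proof.* (of corollary 1.4.2) Let $\mathcal L(s)=\prod_p\mathcal L_p(s)$ be the operator on $H^1(X(N)(\mathbb C),W_{\mathbb C})$ given on the $\pi$-part by the Euler product $L(f_\pi,s-j)$. Thus $\mathcal L(0)=0$ and $\mathcal L'(0)=\Lambda$.

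Let $\varphi_p$ be a Schwartz function on $B_p$. By the local theory of [GJ], the quotients $\mathcal Z_p(\varphi_p,s)/L(\pi_p,s-\frac12)$ are Laurent polynomials in $p^{-s}$, and their matrix coefficients generate the unit ideal. Evaluation at $s=0$ is therefore a non-zero equivariant map from Schwartz functions to the irreducible $G(\mathbb Q_p)^2$-module $\pi_p\otimes\pi_p^\vee$. Hence it is onto. In particular, every endomorphism of $\pi_p^{K_p}$ comes from a $K_p$-bi-invariant $\varphi_p$.

For bi-invariant $\varphi_p$ with rational values, put

$$\mathcal U_p(s)=\mathcal L_p(s)^{-1}\mathcal Z_p(\varphi_p,s).$$

This is a Laurent polynomial in $p^{-s}$. Its coefficients are rational operators, because Hecke operators are rational and the Euler factors of newforms are compatible with $\mathrm{Aut}(\mathbb C)$. We choose $\varphi=\bigotimes\varphi_p$ as follows.

- For $p\mid N\,\mathrm{disc}\,B$, choose a rational bi-invariant $\varphi_p$ with $\mathcal U_p(0)$ invertible. This is possible: for each of the finitely many $\pi$, it is a non-empty Zariski open condition. After translating by a power of $p$, we may assume that $\varphi_p$ is supported on $\mathcal O_p$.
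- For two further primes $p_1,p_2$, take the characteristic function of $\mathcal O_p^\times$. Then $\mathcal U_p(0)=\mathcal L_p(0)^{-1}$. This is invertible, since the inverse roots of the Euler factors have absolute value $p^{(m+1)/2}>1$.
- For all other $p$, take the characteristic function of $\mathcal O_p$. Then $\mathcal U_p=1$.

We obtain $\mathcal Z'(\varphi,0)=\Lambda\,\mathcal U$, where $\mathcal U$ is an automorphism of each rational space $H^1(X(N)(\mathbb C),W_{k,j})^-$.

For a suitable multiple $N'$ of $12Np_1p_2$, the function $\varphi$ is a function on $\mathcal O/N'$. The elements of its support have order divisible by $p_1p_2$. Apply 1.4.1 and 1.3.2 at level $N'$ to the classes $\eta$ coming from level $N$, and take the trace back to level $N$. □

*Proof.* (of corollary 1.4.3) Let $R^q=\Lambda^q(B^r)^\vee$ be the $q$-th direct image of $\mathbb Q$ under $V\to X$. The eigenspaces of $[2]^*$ are cut out by algebraic projectors, and they give

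$$H^i(V)=H^0(X,R^i)\oplus H^1(X,R^{i-1})\oplus H^2(X,R^{i-2}).$$

The $\mathrm{SL}_2$-invariants in tensor powers of $B$ are generated by those of degree two. The latter are spanned by the pull-backs of the Poincaré class under the polarization and the elements of $\mathcal O$. Hence all $G$-morphisms between Tate twists of tensor constructions on $H$ are induced by relative algebraic cycles over $X$.

The two outer summands are therefore sums of copies of $H^0(X)(-i/2)$, embedded by algebraic cycles. (For $H^2$, multiply with an ample class on $X$.) They vanish for odd $i$. For even $i$ we have $n-i/2\ge2$. The assertions for these summands are then Borel's theorem for the field of constants of $X$, combined with the comparison of the regulators of Borel and Beilinson ([Bo], [Bu]).

For the middle summand put $W'=R^{i-1}(n-2)$ and $m=2n-i-3\ge0$. As a representation,

$$W'\cong\Lambda^{i-1}(B^r)\otimes\mathrm{Nm}^{\,n-i-1}.$$

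Its constituents have types $(k,j)$ with $k+2j=m$.

If $j<0$, the twist is critical for forms of weight $k+2$, and the corresponding part of Deligne cohomology vanishes. This case does not occur when $n>i$.

The sum $W''$ of the constituents with $j\ge0$ is a quotient of a sum of copies of $B^{\otimes m}$. We apply the corresponding algebraic correspondences to the classes of 1.4.2. This yields integral classes on $V$ whose regulators fill out $\Lambda\cdot H^1(X(\mathbb C),W''(1))^+$. As $\Lambda$ is invertible, a) follows.

Let $n>i$, so that $W''=W'$. Each $\pi$ occurs in $H^1(X,W')$ through two-dimensional Galois representations, on which $F_\infty$ has both signs. By [O] and [Ca], the $L$-function of $H^1(X,W'^\vee)$, including its bad factors, is therefore the determinant of $\mathcal L(s)$ on one eigenspace of $F_\infty$. Since $W'^\vee\cong R^{i-1}(i+1-n)$, the determinant of $\Lambda$ on that eigenspace is $L^*(H^1(X,R^{i-1}),i+1-n)$. Choose a subspace of the above classes which maps isomorphically onto $\Lambda\cdot H^1(X(\mathbb C),W'(1))^+$, and add Borel's classes. This proves b). □

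## A The equivariant polylogarithm

We prove proposition 1.2.1. The superscript $(1)$ denotes the generalized eigenspace of $[a]_*$ for the eigenvalue $1$. Taking it is exact on vector spaces on which $[a]_*$ satisfies a polynomial equation.

**Lemma A.0.1.** *On $H^i_{\mathcal M}(P,m+2)$ and on $H^i_{\mathcal M,P_0}(P,m+2)$, the operator $[a]_*$ satisfies a polynomial equation. In both cases the part $(1)$ vanishes for $i\ne m+4$. Moreover $[a]_*\delta=\delta$, and $[c]^*$ acts on $H^{m+4}_{\mathcal M}(P,m+2)^{(1)}$ by $c^{m+4}$.*

*Proof.* Write $P=P^{[m]}\to\dots\to P^{[0]}=A\times Z$ as a tower of $\mathbb G_m$-torsors. There are Gysin sequences

$$\cdots\to H^i_{\mathcal M}(P^{[\nu-1]},n)\to H^i_{\mathcal M}(P^{[\nu]},n)\to H^{i-1}_{\mathcal M}(P^{[\nu-1]},n-1)\to\cdots .$$

Since $[a]$ is the $a$-th power on the fibres, $[a]^*$ in the middle corresponds to $[a]^*$ on the left and to $a[a]^*$ on the right.

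On $A\times Z$ the eigenvalues of $[a]^*$ are $1,a,\dots,a^4$. The last eigenspace is $H^{*-4}_{\mathcal M}(Z,*-2)$. So on $P$ the operator $[a]^*$ satisfies a polynomial with roots among $1,a,\dots,a^{m+4}$. Its generalized eigenspace for $a^{m+4}$ in $H^i_{\mathcal M}(P,m+2)$ is $H^{i-m-4}_{\mathcal M}(Z,0)$. The same sequences show that $[c]^*$ acts on this space by $c^{m+4}$. It is the part $(1)$, because $[a]_*[a]^*=a^{m+4}$.

By purity, the cohomology with supports is

$$H^{i-4}_{\mathcal M}(Z\times\mathbb G_m^m,m)=\bigoplus_{I\subset\{1,\dots,m\}}H^{i-4-|I|}_{\mathcal M}(Z,m-|I|)\cup\{u_\nu\}_{\nu\in I}.$$

Here $[a]_*$ is the transfer for the $a$-th power map of $\mathbb G_m^m$. It acts on the summand $I$ by $a^{m-|I|}$. □

*Proof.* (of proposition 1.2.1) We omit the weight $m+2$. By (1) and the lemma, the part $(1)$ of the cohomology of $P_\Gamma$ vanishes in degree $m+3$. In degree $m+4$ it maps isomorphically onto the $\Gamma$-invariants of the part $(1)$ for $P$. The same holds with supports in $P_0$. Since $\delta$ is $\Gamma$-invariant, this proves a).

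As $a$ and $c$ are coprime, $[a]$ and $[c]$ form a cartesian square. So $[a]_*$ commutes with $[c]^*$, and $E\delta_\Gamma$ is $[a]_*$-invariant. Consider the exact sequence

$$H^{m+3}_{\mathcal M}(P_\Gamma)\to H^{m+3}_{\mathcal M}((P_U)_\Gamma)\to H^{m+4}_{\mathcal M,P_D}(P_\Gamma)\to H^{m+4}_{\mathcal M}(P_\Gamma).$$

By the lemma, $E$ kills the part $(1)$ of the last group. Hence $E\delta_\Gamma$ has a preimage. The operator $[a]_*-1$ is bijective on the image of the first group. So exactly one preimage is invariant. This proves b).

Over $X$ the operators $[2]_*$ and $[3]_*$ commute with each other and with $E$, and both fix $\delta$. So c) follows from the uniqueness in a) and b). □

## B The polylogarithm in Deligne cohomology

In this appendix we work over $\mathbb C$, in the analytic topology, and take $a=2$.

### B.1 Passage to the logarithm sheaf

The semi-abelian scheme $\mathcal G\to A$ is Cartier dual to the tautological $1$-motive $[\mathbb Z\to A]$. So its fibrewise cohomology $\mathcal L\mathrm{og}=H^1(\mathcal G/A,\mathbb R(1))$ is the Hodge realization of that $1$-motive ([Del], §10). Let $v$ be the flat coordinate on the fibres $B_{\mathbb R}/\mathcal O$. As a $C^\infty$-bundle,

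$$\mathcal L\mathrm{og}=\mathbb R\mathbf 1\oplus H_{\mathbb R},\qquad\nabla\mathbf 1=-dv,\qquad F^0=\mathbb C\mathbf 1\oplus F^0H,\qquad F^1=0.$$

Put $\mathbb L=\mathcal L\mathrm{og}^{\otimes m}$. Let $\mathbb L_i$ be the $C^\infty$-summand with exactly $i$ factors $H$. For $x\in H_{\mathbb C}$ let $\partial_x$ be the derivation of $\mathbb L_{\mathbb C}$ given by $\mathbf 1\mapsto x$ and $H\mapsto0$. These operators commute and are nilpotent. We have $\nabla=d-\partial_{dv}$.

For $U'\subset A$ open, let $\mathcal D(U')$ be the complex of triples $(\omega_{\mathbb R},\omega_F,\omega)$ of $\mathbb L_{\mathbb C}$-valued currents on $U'$. Here $\omega_{\mathbb R}$ has values in $\mathbb L\otimes\mathbb R(2)$, and $\omega_F$ lies in the step $F^2$ of the total Hodge filtration. The differential is

$$(\omega_{\mathbb R},\omega_F,\omega)\mapsto(\nabla\omega_{\mathbb R},\ \nabla\omega_F,\ \omega_{\mathbb R}-\omega_F-\nabla\omega).$$

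Smooth triples form a quasi-isomorphic subcomplex. On $\mathbb L_i$-valued currents we define $[a]^*$ as $a^{m-i}$ times pull-back, and $[a]_*$ as $a^i$ times the trace. We define $[c]^*$, and hence $E$, in the same way.

Let $T$ be the family of maximal compact subgroups of the fibres of $P\to A$. Locally over $A$ it is a constant torus. It acts holomorphically on $P$, since its constant sections are exponentials of constant real combinations of the periods. An element $y\in H_1(\mathcal G/A,\mathbb C)$ defines a vertical vector field $y^{(\nu)}$ on the $\nu$-th factor of $P$. For a form $\omega$ on $P_{U'}$ put

$$\Psi(\omega)(y_1,\dots,y_m)=1^*\Big(\iota_{y_m^{(m)}}\cdots\iota_{y_1^{(1)}}\int_Tg^*\omega\,dg\Big),$$

where $1$ is the unit section of $P\to A$. This is an $\mathbb L_{\mathbb C}$-valued form on $U'$.

**Lemma B.1.1.** *Up to sign, $\Psi$ is a morphism from the Deligne complex of $P_{U'}$ of weight $m+2$ to $\mathcal D(U')[-m]$. It commutes with restriction, with $\Gamma$, with $[c]^*$ and with $[a]_*$. The $F^2$-component of $\Psi r_{\mathcal D}(\delta)$ is the class of $\pm(2\pi i)^2\delta_0\mathbf 1^{\otimes m}$, where $\delta_0$ is the current of integration over the zero section.*

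*Proof.* On $T$-invariant forms the contractions anticommute with $d$. The map $\Psi$ respects real structures. Each contraction lowers the Hodge filtration by at most one. For $y\in F^0H_1$ the vector field has type $(0,1)$, and the filtration is preserved. So $F^{m+2}$ is mapped to $F^2$.

Over $A$, the map $[a]$ factors as an isogeny $P\to[a]^*P$ followed by base change along $[a]:A\to A$. The kernel of the isogeny has order $a^m$ and lies in $T$. Pull-back along it is $a^{m-i}$ on $\mathbb L_i$. The same holds for $c$. This gives the compatibilities.

The regulator is compatible with products and Gysin maps [J]. Hence the $F^{m+2}$-component of $r_{\mathcal D}(\delta)$ is represented by the current

$$\pm(2\pi i)^2\,\delta_{P_0}\wedge d\log u_1\wedge\dots\wedge d\log u_m .$$

The formula for $\Psi$ makes sense for all currents whose wave front set is conormal to the fibres of $P\to A$. These currents compute the same filtered cohomology as smooth forms, since the usual local homotopy operators for $d$ and $\bar\partial$ are pseudodifferential. The current above is of this kind and is $T$-invariant. Finally, $d\log u$ represents $\mathbf 1$ over the zero section. □

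### B.2 Rigidity

**Proposition B.2.1.** *An $[a]_*$-invariant class in $H^3(U_\Gamma,\mathcal D)$ is determined by the image of its residue in the non-equivariant group $H^4_D(A,F^2)$.*

*Proof.* The subvariety $D$ is smooth of codimension $2$. So cohomology with supports in $D$ vanishes in degrees $<4$ for local systems, and in degrees $<2$ for holomorphic vector bundles. The complex $F^2(\Omega^\bullet\otimes\mathbb L)$ consists of vector bundles and starts in degree $2$. It follows that $H^i_D(A,\mathcal D)=0$ for $i<4$, and that $H^4_D(A,\mathcal D)$ injects into $H^4_D(A,F^2)$.

By (1), $H^3_D(A_\Gamma,\mathcal D)=0$, and $H^4_D(A_\Gamma,\mathcal D)$ also injects into $H^4_D(A,F^2)$. So the difference of two classes as in the statement is an $[a]_*$-invariant element of the subspace $H^3(A_\Gamma,\mathcal D)$.

It remains to show that $1$ is not an eigenvalue on this space. The sheaf $\mathbb L$ is filtered, and its graded pieces are sums of the pure variations $H^{\otimes i}$. Consider the cohomology of $A$ in degree $\le3$ with coefficients in $H^{\otimes i}$. By the Leray spectral sequence, the eigenvalues of $[a]_*$ on it are $a^{4-q+i}$ with $q\le3$. None of them is $1$. The cohomology of $F^2$ is a subspace, by Hodge theory. The long exact sequences and (1) now give the claim. □

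### B.3 An explicit cocycle

We work on $\mathcal H\times\mathfrak h\times[0,1]\times B_{\mathbb R}/\mathcal O$. The factors $\mathfrak h$ and $[0,1]$ do not count for the Hodge filtration. The leaves $v=\mathrm{const}$ are holomorphic, so $\mathrm{vol}$ has type $(2,2)$.

Fix $0\ne\ell\in\mathcal O^\sharp$ and write $x=x_\ell$. Consider the forms $\psi(\mathrm{Tr}\,\ell v)\,\omega$, where the coefficients of $\omega$ do not depend on $v$. On them $\nabla$ acts through

$$\omega\mapsto d\omega+\big(2\pi i\,\mathrm{Tr}(\ell\,dv)-\partial_{dv}\big)\wedge\omega .$$

Let $\iota_x$ be contraction with the vertical vector $x$, and put

$$\iota=(2\pi i-\partial_x)^{-1}\iota_x,\qquad\iota'=d\iota+\iota d .$$

Since $\mathrm{Tr}(\ell x)=1$, we have $\nabla\iota+\iota\nabla=1+\iota'$. So $1+\iota'$ commutes with $\nabla$. It is invertible, because $\iota'$ lowers the degree in $dv$. The form $\psi(\mathrm{Tr}\,\ell v)\,\mathrm{vol}\,\mathbf 1^{\otimes m}$ is closed. Therefore

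$$\Omega_\ell=\psi(\mathrm{Tr}\,\ell v)\,(1+\iota')^{-1}\iota(\mathrm{vol}\,\mathbf 1^{\otimes m})\qquad\text{satisfies}\qquad\nabla\Omega_\ell=\psi(\mathrm{Tr}\,\ell v)\,\mathrm{vol}\,\mathbf 1^{\otimes m}.$$

**Lemma B.3.1.** *The sum $\Omega=\sum_{\ell\ne0}\Omega_\ell$ is a $\Gamma$-invariant current on $A\times\mathfrak h\times[0,1]$. It depends smoothly on $(\tau,w,\theta)$ and is smooth off the zero section. Moreover:*

**a)** *$\nabla\Omega=(\delta_0-\mathrm{vol})\mathbf 1^{\otimes m}$ and $[a]_*\Omega=\Omega$.*

**b)** *$\Omega|_{\theta=0}\in F^2$, and $\overline\Omega$ is the pull-back of $\Omega$ under $\theta\mapsto1-\theta$.*

*Proof.* Consider the component of $\Omega_\ell$ of degree $q$ in $dv$ with values in $\mathbb L_i$. It is $\psi(\mathrm{Tr}\,\ell v)$ times a smooth function of $\ell\neq 0$, homogeneous of degree $-(4-q+i)$. A Fourier series with such coefficients is a distribution. It is smooth off $v=0$, by repeated summation by parts. Property 3 in 2.1 gives the descent to $A$ and the invariance under $\Gamma$.

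The first formula in a) is Poisson summation. On the component above, $[a]_*$ turns the character of $a\ell$ into $a^{4-q+i}$ times the character of $\ell$. It kills the characters which are not divisible by $a$. By homogeneity $[a]_*\Omega=\Omega$.

For $\theta=0$ we have $x\in F^0H$. So $\iota_x$ and $\partial_x$ preserve the Hodge filtration. So does $\nabla$, and hence so does $1+\iota'$. As $\mathrm{vol}\,\mathbf 1^{\otimes m}\in F^2$, we get $\Omega|_{\theta=0}\in F^2$. Finally, properties 1 and 2 in 2.1 show that $\overline{\Omega_\ell}$ is $\Omega_{-\ell}$ with $\theta$ replaced by $1-\theta$. □

**Corollary B.3.2.** *The class $\Psi r_{\mathcal D}(\mathcal P\mathrm{ol})\in H^3(U_\Gamma,\mathcal D)$ is represented by*

$$\pm(2\pi i)^2E\Big(\Omega|_{\theta=1/2},\ \Omega|_{\theta=0},\ \int_0^{1/2}\Omega\Big).$$

*Proof.* The operator $E$ kills $\mathrm{vol}\,\mathbf 1^{\otimes m}$. By B.3.1 the expression is therefore an $[a]_*$-invariant cochain on $A_\Gamma$ with coboundary

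$$\pm(2\pi i)^2E\,(\delta_0\mathbf 1^{\otimes m},\delta_0\mathbf 1^{\otimes m},0).$$

So it is a cocycle on $U_\Gamma$. By B.1.1 its residue in $H^4_D(A,F^2)$ is that of $\Psi r_{\mathcal D}(\mathcal P\mathrm{ol})$, for the right choice of sign. Apply B.2.1. □

### B.4 Values at torsion sections

*Proof.* (of theorem 2.1.1) Let $\Psi_Z$ be the analogue of $\Psi$ for the abelian scheme $Z\to X$. On cohomology it is the projection to the summand $M$.

The homomorphism $A^\vee\to\mathcal G_t$ induces a map $t^*\mathcal L\mathrm{og}\to H_{\mathbb R}$. This map is $N$ on $H$. It kills $\mathbf 1$, because $H_{\mathbb R}\cap F^0=0$. So $\sigma_t^*:t^*\mathbb L\to W_{\mathbb R}$ is $N^m$ times the projection to $\mathbb L_m$.

Over $t$ we have $T=\sigma_t(Z)\cdot U(1)^m$. Hence, on forms,

$$\sigma_t^*\Psi(\omega)=\int_{U(1)^m}\Psi_Z\,\sigma_t^*g^*\omega\ dg .$$

Take for $\omega$ a cocycle representing $r_{\mathcal D}(\mathcal P\mathrm{ol})$. The class of the integrand lies in a finite dimensional Betti cohomology group and depends continuously on $g$. The connected group $\mathbb G_m^m(\mathbb C)$ acts trivially on the Betti cohomology of $P_U$, hence unipotently on the Deligne–Beilinson cohomology of $(P_U)_\Gamma$. So its torsion points act trivially. They are dense in $U(1)^m$, and the class of the integrand is therefore constant. This shows

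$$\Psi_Z\,r_{\mathcal D}\mathrm{Eis}(t)=\sigma_t^*\Psi\,r_{\mathcal D}(\mathcal P\mathrm{ol}).$$

We evaluate the right hand side with B.3.2. Since $ct=t$, the operator $E$ becomes the non-zero scalar $c^4-c^{-m}$. On $X$ the step $F^2$ is zero, so the class is given by the imaginary part of the third component. By B.3.1 b), that imaginary part is $\frac12(2\pi i)^2\int_0^1\sigma_t^*\Omega$, up to the rational factors just mentioned. It is a closed $\Gamma$-invariant form.

Along $t$ we have $dv=0$. So only the term of $\Omega_\ell$ with four contractions survives. It equals

$$\pm\,\psi(\mathrm{Tr}\,\ell t)\,\mathrm{vol}(x,dx,dx,dx)\,(2\pi i-\partial_x)^{-4}\mathbf 1^{\otimes m}.$$

The derivatives of $(2\pi i-\partial_x)^{-1}$ do not contribute, as $\mathrm{vol}$ is alternating. The $\mathbb L_m$-component of $(2\pi i-\partial_x)^{-4}\mathbf 1^{\otimes m}$ is

$$\binom{m+3}{3}\,m!\,(2\pi i)^{-m-4}x^{\otimes m}.$$

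By the summation by parts in 2.1, the value of the Fourier series at $t$ is given by the limit defining $\Theta_t$. Hence $\int_0^1\sigma_t^*\Omega\doteq(2\pi i)^{-m-4}\Theta_t$. □

## C The archimedean integral

*Proof.* (of proposition 2.2.1) Property 3 in 2.1 shows that $\mathcal K_\epsilon$ commutes with $\mathrm{GL}_2(\mathbb R)$. So it preserves forms on $X(\mathbb C)$, and we may work on one half plane.

*Estimates.* Choose an $\mathrm{SL}_2(\mathbb R)$-equivariant family of norms $|\cdot|_\tau$ on $W_{\mathbb C}$, and put $\varrho=\mathrm{dist}(\tau,w)$. Move $(\tau,w)$ to $(i,i)$ by $\mathrm{SL}_2(\mathbb R)^2$. This transforms $\kappa_1$ into a $\kappa_\ell$ with $\|\ell\|^2=\cosh\varrho$. By homogeneity, $\kappa_1$ and its derivatives are $O(e^{-(m+4)\varrho/2})$, as operators from $|\cdot|_w$ to $|\cdot|_\tau$. The form $\eta$ is bounded, since $X(\mathbb C)$ is compact. Circles of radius $\varrho$ have length $O(e^\varrho)$. This proves the first assertion, by dominated convergence.

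*Reduction to a constant.* Let $x=x_1$. The form $x^{\otimes m}\mathrm{vol}(x,dx,dx,dx)$ is the pull-back of a holomorphic $3$-form on the affine $3$-space $\{\mathrm{Tr}=1\}$. So it is closed. It vanishes for $\theta=0$ and $\theta=1$, where $x$ lies on the complex surface $\{\mathrm{Tr}=1,\ \det=0\}$. Hence $\kappa_1$ is closed.

Let $\eta$ be closed, and put $F(\tau,w)=\int_\tau^w\eta$. Then

$$d(\kappa_1F)=\kappa_1\wedge\big(\eta(w)-\eta(\tau)\big).$$

Both $|F|_w$ and $|\eta(\tau)|_w$ are $O((1+\varrho)e^{m\varrho/2})$. So all forms involved, and their derivatives, are $O((1+\varrho)e^{-2\varrho})$. Integration over $w$ therefore commutes with $d$, and

$$\mathcal K_0\eta=C\eta\pm d\int_w\kappa_1F,\qquad C=\int_w\kappa_1 .$$

The primitive $\int_w\kappa_1F$ is equivariant, so it is a section over $X(\mathbb C)$. Since $\kappa_1$ is closed, $C$ does not depend on $\tau$. By equivariance it commutes with $\rho(\mathrm{GL}_2^+(\mathbb R))$. It also lies in the span of $\rho(B_{\mathbb C})$. So it is a scalar on $W_{k,j}$. If $\chi$ denotes the character of $\mathrm{Sym}^k\otimes\det^j$, this scalar is

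$$\frac1{k+1}\int_{w,\theta}\chi(x)\,\mathrm{vol}(x,dx,dx,dx).$$

*Evaluation.* Take $\tau=i$ and write matrices in the basis $e_i,\bar e_i$. Then $h=2\,\mathrm{diag}(1-\theta,\theta)$. The matrix $Q_w$ is proportional to $\left(\begin{smallmatrix}1&\zeta\\ \bar\zeta&1\end{smallmatrix}\right)$, where $w\mapsto\zeta$ is a diffeomorphism onto the unit disc. Thus

$$x=\begin{pmatrix}1-\theta&(1-\theta)\zeta\\ \theta\bar\zeta&\theta\end{pmatrix}.$$

The covolume of $\mathcal O$ in $M_2(\mathbb R)$ is $\mathrm{disc}\,B$. So $\mathrm{vol}$ is a rational multiple of the standard volume form, which is invariant under conjugation. Hence

$$\mathrm{vol}(x,dx,dx,dx)\doteq dx_{11}\,dx_{12}\,dx_{21}=-\theta(1-\theta)\,d\theta\,d\zeta\,d\bar\zeta .$$

As $\mathrm{Tr}\,x=1$, the value $\chi(x)$ is a polynomial with integer coefficients in

$$\det x=\theta(1-\theta)(1-|\zeta|^2).$$

The integral therefore lies in $2\pi i\,\mathbb Q$. In the interior $0<\det x\le\frac14$, so the eigenvalues of $x$ are real and positive, and $\chi(x)>0$. Hence the integral is not zero. □
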